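\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title[Codimension of unstable singularities]{The codimension of unstable singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

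\begin{abstract}
We show that the index of a shrinker is a lower bound for the codimension of the set of initial hypersurfaces whose mean curvature flow develops that singularity at its first singular time. This holds for closed shrinkers in every dimension and for all shrinkers in $\R^3$. There are two main theorems. The first says that a singularity of index $k$ is destroyed by a small initial perturbation in any direction outside a linear subspace of codimension $k$. The second says that the initial data producing a singularity of index at least $k$ lie in countably many Lipschitz graphs of codimension $k$. Consequently, the first singularities of a generic $m$-parameter family of flows in $\R^3$ have index at most $m$. The main tool is a weighted stability estimate for the spacetime distance between two flows, which remains valid in Type II regions.
\end{abstract}

\maketitle

\section{Introduction}

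Let $M_0\subset\R^{n+1}$ be a closed, connected, smoothly embedded hypersurface. Its mean curvature flow (MCF)
\[
\partial_t x=-H\bn
\]
is smooth up to a finite first singular time $T$. A singular point $(x_0,T)$ is studied through the rescaled mean curvature flow (RMCF) $\hat M_\tau=e^{\tau/2}(M_{T-e^{-\tau}}-x_0)$. By Huisken's formula \cite{Hui}, the Gaussian area
\[
\cF(M)=(4\pi)^{-n/2}\int_M e^{-|x|^2/4}\,d\mu
\]
does not increase along the RMCF. Its critical points, the solutions of $H=\frac12\langle x,\bn\rangle$, are called shrinkers. Here they are always smooth, connected and properly embedded. We say that the singularity is \emph{modeled on} a shrinker $\Sigma$ if $\hat M_\tau\to\Sigma$ locally smoothly with multiplicity one as $\tau\to\infty$. The Gaussian density at $(x_0,T)$ is then $\cF(\Sigma)$. It equals the entropy $\lambda(\Sigma)$, the supremum of $\cF$ over all translates and dilates of $\Sigma$ \cite{CM12}.

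The linearization of the RMCF at $\Sigma$ is $\partial_\tau w=Lw$, where
\[
L=\Delta-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12 .
\]
If $|A|$ is bounded, $L$ has discrete spectrum in the Gaussian $L^2$ space. Let $I$ be the number of its positive eigenvalues, counted with multiplicity. Moving the singular point produces the eigenfunctions $H$ and $\langle y,\bn\rangle$, with eigenvalues $1$ and $\frac12$. They span a space of dimension $n+2$ unless $\Sigma$ splits off a line. The \emph{index} of $\Sigma$ is
\[
\ind(\Sigma)=I-(n+2).
\]
It vanishes for spheres and cylinders and is positive for all other nonflat shrinkers \cite{CM12,Imp}.

For a gradient flow in finite dimensions, the points attracted by a critical point of index $k$ form a set of codimension at least $k$. For the MCF the analogue of the case $k=1$ is well understood in $\R^3$. There a generic flow has only spherical and cylindrical singularities, by work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCS} and of Bamler and Kleiner \cite{BK}. These singularities are moreover generically nondegenerate, by Sz\'ekelyhidi \cite{Sz} and Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}. On the other hand, Chu and Sun \cite{ChuSun} found one-parameter families in which an unstable singularity cannot be removed. What happens in generic families with several parameters is raised as a question in \cite{DHS}. In this paper we prove the codimension bound for every $k$, at the first singular time.

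\subsection{Avoiding unstable singularities}
We treat the following singularities.

\begin{Def}\label{DefAdm}
A singular point $(x_0,T)$ at the first singular time, modeled on $\Sigma$, is \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\Sigma$ is closed;
\item[(b)] $n=2$ and $\Sigma$ is not the round cylinder;
\item[(c)] every singularity at time $T$ is modeled on a closed or smoothly asymptotically conical shrinker.
\end{enumerate}
\end{Def}

In case (b) nothing is assumed about the other singular points, and $\Sigma$ may have cylindrical ends.

Fix $\alpha\in(0,1)$ and a smooth vector field $\xi$ along $M_0$ that is transverse to $M_0$, for instance $\xi=\bn$. For small $v\in C^{2,\alpha}(M_0)$ let $M^v_t$ be the MCF starting from $M_0^v=\{x+v(x)\xi(x)\}$. A \emph{weak flow} of $M_0^v$ is a unit-regular integral Brakke flow that agrees with $M^v_t$ until its first singular time. Weak flows exist by \cite{Ilm94,Whi}.

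\begin{Thm}\label{ThmLocal}
Suppose that the MCF of $M_0$ has an admissible singularity $(x_0,T)$ modeled on $\Sigma$. Then there are a constant $\eps_0>0$ and a closed subspace $Z\subset C^{2,\alpha}(M_0)$ of codimension exactly $\ind(\Sigma)$, with a complement consisting of smooth functions, such that the following holds. For every $\theta>0$ there is $\eps>0$ such that, whenever
\[
0<\|v\|<\eps\quad\text{and}\quad \dist(v,Z)\ge\theta\|v\|,
\]
\begin{enumerate}
\item every weak flow of $M_0^v$ has Gaussian density at most $\cF(\Sigma)-\eps_0$ at all spacetime points within distance $\eps$ of $(x_0,T)$;
\item if $\Sigma$ is closed, then $\lambda(M^v_t)<\lambda(\Sigma)-\eps_0$ at some time $t$ before the first singular time of $M^v_t$.
\end{enumerate}
\end{Thm}

The closest earlier result is Theorem 1.1 of Sun and Xue \cite{SX}. For closed nonspherical $\Sigma$, it gives an open dense set of directions along which small perturbations push the entropy below $\lambda(\Sigma)$. Theorem \ref{ThmLocal} contains it, and confines the exceptional directions to a linear subspace of codimension $\ind(\Sigma)$. Avoidance theorems for noncompact shrinkers were proved in \cite{CCMS,CCS,SXc}. All of these works rely on positive perturbations, which detect only the first eigenfunction of $L$. For initial data close to a closed shrinker itself, Colding and Minicozzi \cite{CM19} analyzed the stable set using all the unstable modes.

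\subsection{The global stable set and generic families}
It is pointed out in \cite{SX} that a local stable manifold cannot be made global by running the flow backward. Our second theorem bounds the size of the global stable set. It does so for all shrinkers at once, although these are not classified and might come in continuous families.

For $k\ge1$, let $\cB_k$ be the set of closed, connected, smoothly embedded hypersurfaces whose MCF has an admissible singularity modeled on a shrinker of index at least $k$. Given such a hypersurface $N$, not necessarily in $\cB_k$, let $E_N$ be the space $C^\infty(N)$ with the $C^{2,\alpha}$ norm. We use the chart $a\mapsto N_a=\{x+a(x)\bn(x)\}$, defined for those $a\in E_N$ with $\max|a|$ less than the normal injectivity radius of $N$. A \emph{Lipschitz graph of codimension $k$} in $E_N$ is a set $\{z+\phi(z):z\in Y\}$, where $E_N=Y\oplus V$, $Y$ is closed, $\dim V=k$, and $\phi:Y\to V$ is Lipschitz.

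\begin{Thm}\label{ThmGlobal}
In every chart, $\cB_k$ is contained in a countable union of Lipschitz graphs of codimension $k$.
\end{Thm}

Let $P$ be a compact $m$-manifold, possibly with boundary, and let $N$ be a closed connected $n$-manifold. An \emph{$m$-parameter family} is a smooth map $f:P\times N\to\R^{n+1}$ such that each $f_s=f(s,\cdot)$ is an embedding. With the $C^\infty$ topology, these families form a Baire space.

\begin{Cor}\label{CorFam}
For a residual set of $m$-parameter families and every $k\ge1$, the set $\{s\in P: f_s(N)\in\cB_k\}$ is empty if $k>m$, and has Hausdorff dimension at most $m-k$ if $k\le m$.
\end{Cor}

\begin{Cor}\label{CorR3}
Let $n=2$. For a residual set of $m$-parameter families, if a member of the family has a singularity at its first singular time modeled on $\Sigma$, then
\[
\ind(\Sigma)\le m\quad\text{and}\quad \operatorname{genus}(\Sigma)\le\tfrac32(m+3).
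\]
If $m=1$, then $\Sigma$ is the sphere, the cylinder, or has $I=5$. If $m\le2$, then $\Sigma$ is not the Angenent torus.
\end{Cor}

The genus bound does not depend on the genus of the initial surfaces. The case $m=1$ is a step toward a conjecture in \cite{ChuSun}, which predicts that generic one-parameter families need only one shrinker besides the sphere and the cylinder, and that it has $I=5$.

\begin{Rk}
\begin{enumerate}
\item In $\R^3$, every tangent flow at the first singular time is a multiplicity one shrinker \cite{Ilm95,BK}. So ``modeled on $\Sigma$'' only asks that the tangent flow be unique. This is known for closed, cylindrical and asymptotically conical tangent flows \cite{Sch,CM15,CS}, and the preprint \cite{OAI} establishes the remaining case. Our proofs do not use \cite{OAI}. Given that result, Corollary \ref{CorR3} applies to every singularity at the first singular time.
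\item Unlike \cite{CCMS,CCS,DHS}, we do not treat singularities that the unperturbed flow forms after its first singular time. Also, Theorem \ref{ThmGlobal} is a lower bound for the codimension. We do not claim that $\cB_k$ fills out a manifold of codimension $k$.
\end{enumerate}
\end{Rk}

\subsection{Ideas of the proofs}
We have to excite all $I$ unstable modes from the initial time. We then have to show that nothing else in the flow can cancel them.

The first task is linear. By backward uniqueness for the adjoint equation, solutions of the variational equation can approximate any prescribed function at a later time. This device is classical for semilinear equations \cite{Hen,HV}, and was used for cylindrical singularities in \cite{SX22,Sz,DHS}.

The second task is the main one. If $\Sigma$ is noncompact, the rescaled flow may have unbounded curvature far from the origin, and the normal distance between two flows may grow very fast there. We therefore measure the distance between their \emph{spacetime tracks}. This distance behaves like normal distance where the curvature is bounded, and like a time shift where it is large. We prove that over one dyadic scale it grows by at most a fixed factor, even with an exponential weight (Proposition \ref{PropStab}). The barrier is a variable time shift followed by a parallel displacement of variable size. Constant time shifts serve as barriers in \cite{Sz}. For Jacobi fields on cylindrical ends, Colding and Minicozzi \cite{CM26} use weighted multiples of $H$ with a correction built from $1/H$, and our displacement is a nonlinear counterpart of that correction. It also resembles Caffarelli's sup-convolutions with variable radius \cite{Caf}.

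The weighted estimate yields a three-annulus lemma in the manner of Simon \cite{Sim}. From it we obtain the subspace $Z$, and we show that the other perturbations grow until a definite amount of Gaussian area is lost. Theorem \ref{ThmLocal} is a cone condition at each point of $\cB_k$, and a standard covering argument turns it into Theorem \ref{ThmGlobal}.

\subsection{Organization of the paper}
Section \ref{SSetup} introduces the distance and proves the three-annulus lemma. Section \ref{SLocal} proves Theorem \ref{ThmLocal}, and Section \ref{SGlobal} proves Theorem \ref{ThmGlobal} and the corollaries. Appendix \ref{STrack} studies the geometry of the spacetime track, and Appendix \ref{SBarrier} proves the stability estimate.

\section{The setup near a singularity}\label{SSetup}

In this section and the next, we fix a flow with an admissible singularity $(x_0,T)$ modeled on $\Sigma$. Constants may depend on this flow. The shrinker $\Sigma$ has bounded curvature and does not split off a line; see Appendix \ref{STrack}. For functions on $\Sigma$, $\|\cdot\|_2$ is the Gaussian $L^2$ norm. A function on a normal graph over part of $\Sigma$ is \emph{transplanted} to $\Sigma$ by the graph map.

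\subsection{The distance between two flows}
Let $\cM=\{(x-x_0,t-T):x\in M_t,\ 0\le t<T\}$ be the spacetime track, centered at the singular point. Put
\[
\cP=C^{2,\alpha}(M_0)\times\R^{n+1}\times\R,\qquad \|(v,y,h)\|=\|v\|+|(y,h)|.
\]
For $p=(v,y,h)$ in a fixed small ball of $\cP$, let $\cM^p$ be any weak flow of $M_0^v$, translated so that $(x_0+y,T+h)$ becomes the origin. We call these the \emph{perturbed flows}. Their entropies are uniformly bounded. We use the same symbol for a flow and its spacetime support.

For a flow $\cN$, let $\cN^{(j)}$ be its image under $(x,t)\mapsto(2^jx,4^jt)$, and let $\hat N_\tau$ be its RMCF centered at the origin. With $\tau_j=j\log4$, the time $-1$ slice of $\cN^{(j)}$ is $\hat N_{\tau_j}$. Write $\cF_j(\cN)=\cF(\hat N_{\tau_j})$, which is nonincreasing in $j$. Using the Euclidean metric on $\R^{n+1}\times\R$, define
\[
d_j=\min\{1,\dist(\cdot,\cM^{(j)})\},\qquad
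D_j(\cN)=\sup_{(x,-1)\in\cN^{(j)}}e^{-\beta|x|}\,d_j(x,-1).
\]
The constant $\beta$ is fixed by the next proposition, which is proved in Appendix \ref{SBarrier}.

\begin{Prop}\label{PropStab}
There are $\beta\in(0,\frac12]$, $C_0\ge1$ and $j_0$ such that for all $j\ge j_0$ and all perturbed flows $\cN$,
\[
d_j(x,t)\le C_0e^{\beta|x|}D_j(\cN)\qquad\text{for }(x,t)\in\cN^{(j)},\ -1\le t\le-\tfrac14 .
\]
\end{Prop}

The dilation $(x,t)\mapsto(2x,4t)$ is $4$-Lipschitz. Hence
\begin{equation}\label{EqTail}
e^{-\beta|x|}d_{j+1}(x,-1)\le4C_0e^{-\beta|x|/2}D_j(\cN)\qquad\text{for }(x,-1)\in\cN^{(j+1)},
\end{equation}
and in particular $D_{j+1}\le4C_0D_j$. Fix $R>1$ with $4C_0e^{-\beta(R-1)/2}\le1$. If $\Sigma$ is closed, we also require $\Sigma\subset B_{R-1}$.

Let $J_v$ be the solution of the variational equation $\partial_tJ=\Delta J+|A|^2J$ along $M_t$ with initial value $v\langle\xi,\bn\rangle$. For $p=(v,y,h)$ put
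\[
J_p=J_v-\langle y,\bn\rangle-hH .
\]
The flow depends differentiably on its initial data. So on any compact time interval in $(-T,0)$, the flow $\cM^p$ is, for small $p$, the normal graph of $J_p+o(\|p\|)$ over $\cM$. The function $\hat J_p=e^{\tau/2}J_p$ on $\hat M_\tau$ solves the linearized RMCF equation. The unit normal of the spacetime track of an MCF is $(\bn,H)/\sqrt{1+H^2}$. Therefore, for each fixed $j\ge j_0$,
\begin{equation}\label{EqLin}
D_j(\cM^p)=|p|_j+o(\|p\|),\qquad\text{where}\quad
|p|_j:=\max_{\hat M_{\tau_j}}\frac{e^{-\beta|x|}\,|\hat J_p|}{\sqrt{1+H^2}} .
\end{equation}
Each $|\cdot|_j$ is a continuous seminorm on $\cP$. Apply Proposition \ref{PropStab} and \eqref{EqTail} to $\cM^{\eps p}$ and let $\eps\to0$. This shows that both hold for $J_p$, with $D_j$ replaced by $|p|_j$, and with $d_j$ replaced by $2^j|J_p|/\sqrt{1+H^2}$ on $\cM^{(j)}$.

\subsection{Dynamics near the shrinker}
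A perturbed flow $\cN$ is \emph{$\delta$-close at scale $j$} if
\[
D_j(\cN)\le\delta,\qquad \cF_j(\cN)\le\tfrac32\cF(\Sigma),\qquad\cF_{j+1}(\cN)\ge\tfrac12\cF(\Sigma).
\]
Let $w_+$ denote the projection of $w\in L^2(\Sigma)$ onto the \emph{unstable space}, the sum of the eigenspaces of $L$ with positive eigenvalue. Let $\mu$ be the least positive eigenvalue, and put $\gamma=4^\mu>1$.

\begin{Lm}\label{LmLimit}
There is $C_1\ge1$ with the following property. Let $j_i\to\infty$, and consider one of two situations.
\begin{enumerate}
\item[(i)] The flows $\cN_i$ are $\delta_i$-close at scale $j_i$, with $\delta_i\to0$. Put $b_i(m)=D_{j_i+m}(\cN_i)$. Let $w_i(\cdot,s)$ be the graph function over $\Sigma$ of the RMCF of $\cN_i$ minus that of $\cM$, both at time $\tau_{j_i}+s$.
\item[(ii)] We have $p_i\in\cP$. Put $b_i(m)=|p_i|_{j_i+m}$, and let $w_i(\cdot,s)$ be the transplantation of $\hat J_{p_i}(\cdot,\tau_{j_i}+s)$.
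\end{enumerate}
Assume $b_i(0)>0$. In case (i) the shifted RMCFs converge to $\Sigma$ locally smoothly for $s>0$, so $w_i$ is defined on any compact subset of $\Sigma\times(0,\infty)$ for large $i$. In both cases, along a subsequence, $b_i(m)/b_i(0)\to a_m$ for all $m\ge0$, and $w_i/b_i(0)$ converges locally smoothly on $\Sigma\times(0,\infty)$ to a solution of $\partial_sw=Lw$. For $m\ge1$,
\begin{gather}
\sup_{\Sigma\cap B_R}|w(\tau_m)|\le C_1a_m,\qquad a_m\le\max\Big\{a_{m-1},\ \sup_{\Sigma\cap B_R}|w(\tau_m)|\Big\},\label{EqCore}\\
C_1^{-1}\|w_+(\tau_m)\|_2\le a_m\le C_1\big(1+\|w_+(\tau_m)\|_2\big),\label{EqComp}\\
\|w_+(\tau_{m+1})\|_2\ge\gamma\|w_+(\tau_m)\|_2 .\label{EqGrow}
\end{gather}
\end{Lm}

\begin{proof}
Consider case (i). We have $b_i(m)\le(4C_0)^mb_i(0)\to0$. By Proposition \ref{PropStab}, any Brakke limit of $\cN_i^{(j_i)}$ is supported on $\sqrt{-t}\,\Sigma$ for $-1<t<0$. The limit is unit-regular \cite{SW}, and the entropy bound gives convergence of Gaussian areas. By the constancy theorem, for almost every $t$ the limit is an integer multiple of $\sqrt{-t}\,\Sigma$, and the multiplicity is nonincreasing. The bounds on $\cF_{j_i}$ and $\cF_{j_i+1}$ force the multiplicity to be one for $t<-\frac14$. Unit regularity prevents it from dropping later. The local regularity theorem \cite{Whi,SW} now gives smooth convergence.

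Thus $w_i$ solves a linear parabolic equation whose coefficients converge locally smoothly to those of $\partial_s-L$. The mean curvature of $\Sigma$ is bounded. So, on a given compact set and for large $i$, $|w_i|$ is bounded for $s\in[\tau_m,\tau_{m+1}]$ by a fixed multiple of $d_{j_i+m}$ at the corresponding point of $\cN_i^{(j_i+m)}$. Proposition \ref{PropStab} and interior estimates give a limit $w$ with
\begin{equation}\label{EqBound}
|w(x,s)|\le Ce^{\beta|x|}a_m\qquad\text{for }s\in[\tau_m,\tau_{m+1}],\ s>0 .
\end{equation}
This implies the first inequalities in \eqref{EqCore} and \eqref{EqComp}.

In the supremum defining $b_i(m)$, the points with $|x|\ge R-1$ contribute at most $b_i(m-1)$, by \eqref{EqTail}. The other points lie on the graph over $\Sigma\cap B_R$, and there $d_{j_i+m}\le|w_i(\tau_m)|$. This gives the second inequality in \eqref{EqCore}.

By \eqref{EqBound} and a cutoff argument, $w$ and $\nabla w$ are in Gaussian $L^2$ locally in time. Hence $w$ evolves by the semigroup $e^{sL}$, which gives \eqref{EqGrow}. Moreover $\|w_+(s)\|_2$ is nondecreasing and $\|(w-w_+)(s)\|_2$ is nonincreasing. The latter is at most $C$, by \eqref{EqBound} and $a_0=1$. Iterating \eqref{EqCore} and using interior estimates, we get
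\[
a_m\le\max\Big\{1,\ C\sup_{0<s\le\tau_m}\|w(s)\|_2\Big\}\le C\big(1+\|w_+(\tau_m)\|_2\big).
\]
Case (ii) follows in the same way from the linear versions of Proposition \ref{PropStab} and \eqref{EqTail}.
\end{proof}

Put $\Gamma=2C_1$, and fix an integer $\ell\ge1$ with $\gamma^\ell>8C_1^3$. Let $u(\cdot,\tau)$ be the graph function of $\hat M_\tau$ over $\Sigma\cap B_{R+1}$. It tends to zero smoothly as $\tau\to\infty$. Fix $\eta_0\in(0,\frac12)$ so small that normal graphs over $\Sigma\cap B_{R+1}$ with $C^1$ norm at most $\eta_0$ are embedded, with area element and normal close to those of $\Sigma$.

\begin{Prop}\label{PropGrowth}
There are $\delta\in(0,1)$ and $j_*\ge j_0$ such that the following holds for all $j\ge j_*$.
\begin{enumerate}
\item If $|p|_{j+\ell}\ge\Gamma|p|_j$, then $|p|_{j+2\ell}\ge2\Gamma|p|_{j+\ell}$.
\item If $\cN$ is $\delta$-close at scale $j$ and $D_{j+\ell}(\cN)\ge\Gamma D_j(\cN)>0$, then:
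\begin{enumerate}
\item $D_{j+2\ell}(\cN)\ge2\Gamma D_{j+\ell}(\cN)$ and $\cF_{j+\ell+1}(\cN)\ge\frac12\cF(\Sigma)$;
\item for $\tau_{j+1}\le\tau\le\tau_{j+2\ell}$, $\hat N_\tau$ is smooth in $B_{R+2}$ and contains the graph over $\Sigma\cap B_{R+1}$ of a solution $\tilde u$ of the graphical RMCF, with $\|\tilde u(\cdot,\tau)\|_{C^1}\le\eta_0$;
\item for some $x\in\Sigma\cap B_R$ and some $m$ with $\ell<m\le2\ell$,
\[
|(\tilde u-u)(x,\tau_{j+m})-(\tilde u-u)(x,\tau_{j+\ell})|\ge D_{j+\ell}(\cN).
\]
\end{enumerate}
\end{enumerate}
\end{Prop}

\begin{proof}
If $|p|_j=0$, then $|p|_{j+\ell}=0$ and (1) is trivial. So, if the proposition fails, Lemma \ref{LmLimit} applies to a sequence of counterexamples, and $a_\ell\ge\Gamma=2C_1$. By \eqref{EqComp}, $\|w_+(\tau_\ell)\|_2\ge a_\ell/(2C_1)$. Then \eqref{EqComp} and \eqref{EqGrow} give
\[
a_{2\ell}\ge\frac{\gamma^\ell}{2C_1^2}\,a_\ell>2\Gamma a_\ell .
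\]
Together with the smooth convergence, this shows that (1), (2a) and (2b) hold far out in the sequence. By \eqref{EqCore} there are $m\in(\ell,2\ell]$ and $x\in\Sigma\cap B_R$ with $|w(x,\tau_m)|>2\Gamma a_\ell$, while $|w(x,\tau_\ell)|\le C_1a_\ell$. So (2c) also holds far out in the sequence, a contradiction.
\end{proof}

We enlarge $j_*$ so that $\cF_{j_*}(\cM)<\frac54\cF(\Sigma)$, and we write $j(k)=j_*+k\ell$ for $k\ge0$.

\section{The genericity theorem}\label{SLocal}

\subsection{The variational equation and its stable subspace}
The following lemma is known (compare \cite{HV,SX22,Sz}). We include its short proof.

\begin{Lm}\label{LmDense}
For $0<t_1<T$, the set $\{J_v(\cdot,t_1):v\in C^\infty(M_0)\}$ is dense in $C^0(M_{t_1})$.
\end{Lm}

\begin{proof}
Suppose that a signed measure $\nu$ on $M_{t_1}$ annihilates this set. Let $\psi$ be the solution of the adjoint equation $-\partial_t\psi=\Delta\psi+(|A|^2-H^2)\psi$ with terminal value $\nu$. It is smooth on $[0,t_1)$, and $\int_{M_t}J_v\psi$ does not depend on $t$. Hence $\psi(\cdot,0)=0$. Backward uniqueness for linear parabolic equations with smooth coefficients on a closed manifold \cite{LM} gives $\psi\equiv0$. So $\nu=0$.
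\end{proof}

Define the linear subspace
\[
\widetilde Z=\Big\{p\in\cP:\ \sup_k\Gamma^{-k}|p|_{j(k)}<\infty\Big\}.
\]

\begin{Prop}\label{PropZ}
The subspace $\widetilde Z$ is closed, has codimension $I$, and meets $\{0\}\times\R^{n+2}$ only at $0$. It has a complement $\widetilde V\subset C^\infty(M_0)\times\{0\}$. There are $c,C>0$ such that for all large $k$,
\begin{equation}\label{EqDich}
|z|_{j(k)}\le C\Gamma^k\|z\|\quad(z\in\widetilde Z),\qquad |q|_{j(k)}\ge c(2\Gamma)^k\|q\|\quad(q\in\widetilde V).
\end{equation}
\end{Prop}

\begin{proof}
{\bf Step 1, the dichotomy.}
The sets $O_k=\{p:|p|_{j(k+1)}>\Gamma|p|_{j(k)}\}$ are open. By Proposition \ref{PropGrowth}(1) they increase with $k$, and their elements grow by a factor of at least $2\Gamma$ at each later step. So $\widetilde Z$ is the complement of $\bigcup_kO_k$. Thus $\widetilde Z$ is closed, and the first bound in \eqref{EqDich} holds.

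Let $W$ be a finite-dimensional subspace with $W\cap\widetilde Z=0$. Its unit sphere lies in a single $O_k$. Hence for all large $k$,
\begin{equation}\label{EqW}
|q|_{j(k+1)}\ge2\Gamma|q|_{j(k)}>0\qquad\text{for all }q\in W\setminus\{0\}.
\end{equation}
This gives the second bound in \eqref{EqDich} on any such $W$.

We also record the following fact. Suppose Lemma \ref{LmLimit}(ii) is applied with $p_i\in\widetilde Z$ and $j_i=j(k_i)$. Then $a_{k\ell}\le\Gamma^k$ for all $k$. Since $\gamma^\ell>\Gamma$, \eqref{EqComp} and \eqref{EqGrow} give
\begin{equation}\label{EqNoUnstable}
w_+\equiv0 .
\end{equation}

{\bf Step 2, translations.}
Let $p=(0,y,h)\neq0$. Then $\hat J_p=-e^{\tau/2}\langle y,\bn\rangle-e^\tau hH$ on $\hat M_\tau$. Put $c_j=2^j|y|+4^j|h|$, so that $|p|_j\le c_j$. Along any sequence $j\to\infty$, the functions $\hat J_p(\cdot,\tau_j+s)/c_j$ subconverge to $-e^{s/2}\langle y',\bn\rangle-e^sh'H$ with $(y',h')\ne0$. This limit is nonzero because $\Sigma$ does not split off a line. So $|p|_j$ is comparable to $c_j$, and the limit in Lemma \ref{LmLimit} satisfies $w=w_+\neq0$. By \eqref{EqNoUnstable}, $p\notin\widetilde Z$.

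{\bf Step 3, the codimension is at least $I$.}
Choose $f_1,\dots,f_I\in C_c^\infty(\Sigma)$ whose projections form a basis of the unstable space. For large $j$ we regard them as functions on $\hat M_{\tau_j}$, extended by zero. Lemma \ref{LmDense} gives $p^j_1,\dots,p^j_I\in C^\infty(M_0)\times\{0\}$ with
\[
\max_{\hat M_{\tau_j}}|\hat J_{p_l^j}-f_l|\le1/j .
\]
Suppose that for infinitely many $j=j(k)$ there is a unit vector $c^j\in\R^I$ with $p^j=\sum_lc_l^jp_l^j\in\widetilde Z$. Pass to a subsequence with $c^j\to c$. Then $|p^j|_j$ has a finite positive limit, and Lemma \ref{LmLimit} applies.

The initial values converge uniformly and the solutions are locally bounded. So as $s\to0$, the limit $w$ tends locally uniformly to a positive multiple of $\sum c_lf_l$. By \eqref{EqBound} it does so in $L^2$ as well. Hence $w_+\neq0$, contradicting \eqref{EqNoUnstable}. So for some $j$ the $p_l^j$ span an $I$-dimensional space $\widetilde V$ with $\widetilde V\cap\widetilde Z=0$.

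{\bf Step 4, the codimension is at most $I$.}
Suppose that $W\cap\widetilde Z=0$ and $\dim W=I+1$. Choose compactly supported cutoffs $0\le\chi_j\le1$ on $\Sigma$ that tend to $1$ locally uniformly, such that $\hat M_{\tau_{j+1}}$ contains a $C^2$-small graph over the support of $\chi_j$. For each large $j=j(k)$, choose $q_j\in W\setminus\{0\}$ such that $\chi_j\hat J_{q_j}(\cdot,\tau_{j+1})$ is orthogonal to the unstable space. This function is bounded by $Ce^{\beta|x|}|q_j|_j$. By dominated convergence, the limit in Lemma \ref{LmLimit} has $w_+(\tau_1)=0$, so $w_+\equiv0$. Then \eqref{EqComp} gives $a_\ell\le C_1$, whereas \eqref{EqW} gives $a_\ell\ge2\Gamma$. This is a contradiction.
\end{proof}

\subsection{Leaving the shrinker}

\begin{Prop}\label{PropEscape}
There is $\eps_0\in(0,\frac14)$ with the following property. For every $\theta'>0$ there is $\eps>0$ such that, if $0<\|p\|<\eps$ and $\dist(p,\widetilde Z)\ge\theta'\|p\|$, then for some $j'$
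\[
\cF_{j'}(\cM^p)\le\cF(\Sigma)-2\eps_0 .
\]
If $\Sigma$ is closed, the RMCF of $\cM^p$ is smooth up to and including time $\tau_{j'}$.
\end{Prop}

\begin{proof}
Write $\cN=\cM^p$ and $D_j=D_j(\cN)$. Call $k$ \emph{good} if $\cN$ is $\delta$-close at scale $j(k)$ and $D_{j(k+1)}\ge\Gamma D_{j(k)}>0$.

{\bf Step 1, growth begins.}
Write $p=z+q$ with $z\in\widetilde Z$ and $q\in\widetilde V$. Then $\|q\|\ge\theta'\|p\|$ and $\|z\|\le C\|p\|$. By \eqref{EqDich} there is $k_1$, depending on $\theta'$ but not on $p$, such that
\[
|p|_{j(k_1)}\ge\Gamma^{k_1}|p|_{j(0)}+\|p\| .
\]
If $\eps$ is small, \eqref{EqLin} gives $D_{j(k_1)}>\Gamma^{k_1}D_{j(0)}$. Also, for small $\eps$, $\cN$ is smooth up to rescaled time $\tau_{j(k_1)+1}$, and is $\delta$-close at the scales $j(0),\dots,j(k_1)$. So some $k<k_1$ is good.

{\bf Step 2, growth continues.}
By Proposition \ref{PropGrowth}(2a), if $k$ is good and $D_{j(k+1)}\le\delta$, then $k+1$ is good. The distances grow geometrically along good indices. So a run of consecutive good indices leads to a good $k_2$ with $D_{j(k_2+1)}>\delta$. Put $j=j(k_2)$ and $j'=j+2\ell$. Since
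\[
\delta<(4C_0)^{(k_2+1)\ell}D_{j(0)}\le C(4C_0)^{(k_2+1)\ell}\|p\|,
\]
we can make $j$ as large as we wish by decreasing $\eps$.

If $\Sigma$ is closed, Proposition \ref{PropGrowth}(2b) provides a smooth closed graph in $\hat N_\tau$ throughout this run, up to time $\tau_{j'}$. As long as $\hat N_\tau$ is smooth it is connected, so it equals this graph. Hence no singularity occurs up to time $\tau_{j'}$.

{\bf Step 3, Gaussian area is lost.}
For large $j$ we have $|u|\le\delta/4$ at all times after $\tau_j$. By Proposition \ref{PropGrowth}(2c), at some $x\in\Sigma\cap B_R$ the function $\tilde u$ changes by at least $\delta/2$ between two times in $[\tau_{j+\ell},\tau_{j'}]$. Since $|\nabla\tilde u|\le1$, it changes by at least $\delta/4$ on the geodesic ball of radius $\delta/8$ about $x$. The Cauchy--Schwarz inequality and Huisken's formula give
\[
c\,\delta^{n+2}\le\int_{\tau_{j+\ell}}^{\tau_{j'}}\int_{\Sigma\cap B_{R+1}}|\partial_\tau\tilde u|^2\le C\big(\cF_{j+\ell}(\cN)-\cF_{j'}(\cN)\big).
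\]
So $\cF_{j+\ell}(\cN)-\cF_{j'}(\cN)\ge3\eps_0$ for some $\eps_0\in(0,\frac14)$ independent of $p$ and $\theta'$.

Finally, fix $j''$ with $\cF_{j''}(\cM)<\cF(\Sigma)+\eps_0$. For small $\eps$ we have $j\ge j''$ and $\cF_{j''}(\cN)\le\cF(\Sigma)+\eps_0$. Monotonicity completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{ThmLocal}}
Let $Z$ be the projection of $\widetilde Z$ to $C^{2,\alpha}(M_0)$. By Proposition \ref{PropZ},
\[
Z\times\R^{n+2}=\widetilde Z\oplus(\{0\}\times\R^{n+2}).
\]
So $Z$ is closed and has codimension $I-(n+2)=\ind(\Sigma)$. It has a complement inside $\widetilde V$, which consists of smooth functions.

Suppose $\dist(v,Z)\ge\theta\|v\|$, and let $p=(v,y,h)$ with $(y,h)$ arbitrary. Then
\[
\dist(p,\widetilde Z)\ge\theta\|v\|\qquad\text{and}\qquad\dist(p,\widetilde Z)\ge c|(y,h)|-\|v\| .
\]
Hence $\dist(p,\widetilde Z)\ge\theta'\|p\|$ for some $\theta'=\theta'(\theta)>0$. The density at $(x_0+y,T+h)$ is at most $\cF_{j'}(\cM^p)$, so Proposition \ref{PropEscape} proves (1).

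For (2), let $\Sigma$ be closed. For $X=(x',t')$ and $t<t'$, write $\cF_X(M_t)=\cF((t'-t)^{-1/2}(M_t-x'))$. Suppose there are nonzero $v_i\to0$ with $\dist(v_i,Z)\ge\theta\|v_i\|$ such that $\lambda(M_t^{v_i})\ge\cF(\Sigma)-\eps_0$ for all $t$ less than the first singular time $T_i$.

Fix $i$, and choose centers that almost realize the entropy at times tending to $T_i$. By monotonicity, the Gaussian areas of $M_0^{v_i}$ with these centers are at least $\frac12$. So the centers stay in a bounded set independent of $i$. A limit point $X_i$ has time coordinate at least $T_i$ and satisfies
\begin{equation}\label{EqCenter}
\cF_{X_i}(M_t^{v_i})\ge\cF(\Sigma)-\eps_0\qquad\text{for all }t<T_i .
\end{equation}
Since $\liminf T_i\ge T$, any limit point $X$ of the $X_i$ satisfies $\cF_X(M_t)\ge\cF(\Sigma)-\eps_0$ for all $t<T$. The connected flow $M_t$ shrinks to the point $x_0$ with area tending to zero, so $X=(x_0,T)$. Thus Proposition \ref{PropEscape} applies to $p_i=(v_i,X_i-(x_0,T))$ for large $i$. It gives a time $t<T_i$ at which \eqref{EqCenter} fails. Since $\lambda(\Sigma)=\cF(\Sigma)$, this proves (2). \qed

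\section{The codimension theorem}\label{SGlobal}

\begin{proof}[Proof of Theorem \ref{ThmGlobal}]
Fix a chart, write $E=E_N$, and let $B=\{a:N_a\in\cB_k\}$. The normed space $E$ is separable. Let $\mathcal V$ be the countable family of $k$-dimensional subspaces spanned by elements of a fixed countable dense set. For each $V\in\mathcal V$ fix a closed complement $Y_V$.

For each $a\in B$ choose an admissible singularity $X_a$ of index at least $k$, and let $\Theta_a$ be its density. Apply Theorem \ref{ThmLocal} to $N_a$, taking for $\xi$ the normal of $N$. After identifying $N_a$ with $N$, the perturbation of $N_a$ by $b-a$ is exactly $N_b$. We obtain a closed subspace $Z_a$ of codimension at least $k$ with a smooth complement. Transversality to $Z_a$ is an open condition, so there is $V\in\mathcal V$ with $V\cap Z_a=0$. Hence there are $\theta,K>0$ such that
\[
z\in Y_V,\quad v\in V,\quad \|v\|>K\|z\|\quad\Longrightarrow\quad\dist(z+v,Z_a)\ge\theta\|z+v\| .
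\]
By Theorem \ref{ThmLocal}(1), there is then an integer $i\ge K$ with the following property:
\begin{equation}\label{EqCone}
\begin{gathered}
\text{if $b\in B$ and $\|b-a\|+|X_b-X_a|+|\Theta_b-\Theta_a|<1/i$,}\\
\text{then $b-a=z+v$ with $z\in Y_V$, $v\in V$ and $\|v\|\le i\|z\|$.}
\end{gathered}
\end{equation}

Give $a$ the label $(V,i)$. There are countably many labels. For each $i$, cover $E\times\R^{n+2}\times\R$ by countably many sets of diameter less than $1/i$. This divides $B$ into countably many pieces, on each of which the label is constant and $(a,X_a,\Theta_a)$ stays in one set of the cover. By \eqref{EqCone}, each piece is the graph of an $i$-Lipschitz map from a subset of $Y_V$ to $V$. Extend this map componentwise to a Lipschitz map on $Y_V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFam}]
The product of $P$ and the space of families is second countable. So it suffices to fix $k$ and to work in a neighborhood $\cU\times Q$ of a given pair $(f^0,s_0)$, with $Q$ a compact coordinate ball or half-ball. We may assume that for $f\in\cU$ and $s$ near $Q$, the hypersurface $f_s(N)$ is the normal graph of a function $a_f(s)$ over $N'=f^0_{s_0}(N)$. The map $a_f:Q\to E_{N'}$ is Lipschitz, and it depends continuously on $f$ in the uniform topology.

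Consider one of the graphs given by Theorem \ref{ThmGlobal}. It is the zero set of the Lipschitz map $\Phi(z+v)=v-\phi(z)\in V$. The compact set $S_f=\{s\in Q:\Phi(a_f(s))=0\}$ depends upper semicontinuously on $f$. Hence the condition $S_f=\emptyset$ is open. So is each condition $\mathcal H^\sigma_\infty(S_f)<1/i$, where $\mathcal H^\sigma_\infty$ is the Hausdorff content.

Let $\Pi$ be the nearest point projection to $N'$, and let $\chi$ be a cutoff on $P$ that equals $1$ on $Q$ and is supported near $Q$. For small $v\in V$ put
\[
f^v_s=f_s+\chi(s)\,(v\bn)\circ\Pi\circ f_s .
\]
Then $f^v\to f$ smoothly as $v\to0$, and $a_{f^v}=a_f+v$ on $Q$. Therefore $S_{f^v}=(\Phi\circ a_f)^{-1}(-v)$. Almost every fiber of the Lipschitz map $\Phi\circ a_f:Q\to V\cong\R^k$ is empty if $k>m$. If $k\le m$, almost every fiber has finite $\mathcal H^{m-k}$ measure, by the coarea formula. So the condition $S_f=\emptyset$ is dense when $k>m$, and the conditions with $\sigma>m-k$ are dense when $k\le m$. Intersect over all $i$, all such rational $\sigma$, and the countably many graphs.
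\end{proof}

\begin{proof}[Proof of Corollary \ref{CorR3}]
The cylinder has index zero, and every other $\Sigma$ falls under Definition \ref{DefAdm}(b). So Corollary \ref{CorFam} gives $\ind(\Sigma)\le m$, that is, $I\le m+4$. Impera, Rimoldi and Savo \cite{IRS} proved that $I\ge\frac23\operatorname{genus}(\Sigma)+1$ for every complete properly immersed shrinker in $\R^3$. This gives the genus bound. The only nonflat shrinkers with $I\le4$ are the sphere and the cylinder \cite{Imp}. Finally, Liu \cite{Liu} proved that rotationally symmetric shrinking tori have index at least $3$.
\end{proof}

\appendix

\section{Geometry of the spacetime track}\label{STrack}

We use two results about surfaces in $\R^3$.
\begin{itemize}
\item Every tangent flow at the first singular time is a shrinker of multiplicity one \cite{Ilm95,BK}. It has finitely many ends. Each is smoothly asymptotic, with multiplicity one, to a regular cone or to the round cylinder of radius $\sqrt2$, and different ends have disjoint links at infinity \cite{Wang,BK}.
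\item A nonempty ancient, unit-regular, cyclic, integral Brakke flow with entropy at most $\lambda(S^1\times\R)$ is a static plane, a shrinking sphere, a shrinking cylinder, a bowl soliton or an ancient oval \cite[Theorem 1.2]{CHH}.
\end{itemize}
In particular $\Sigma$ has bounded curvature in case (b) of Definition \ref{DefAdm}. It does not split off a line, because the only embedded shrinking curves are lines and the circle. In cases (a) and (c), $\Sigma$ is compact or has $|A|\to0$ at infinity, and it is not flat, so the same two conclusions hold. Since $M_t$ is connected, (a) is a special case of (c).

A \emph{fine blow-up} is a Brakke limit of parabolic dilations of the flow by factors $1/r_i$ about points $(x_i,t_i)$, where $x_i\in M_{t_i}$, $t_i\to T$ and $r_i^2/(T-t_i)\to0$. Being a limit of smooth embedded flows, it is unit-regular and cyclic.

\begin{Lm}\label{LmFine}
If the flow has an admissible singularity, then every fine blow-up is either a static plane of multiplicity one, or has pairwise disjoint time slices and $H\ne0$ at its regular points.
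\end{Lm}

\begin{proof}
We may assume $x_i\to x_*$. Put $\varrho_i=\max\{|x_i-x_*|,\sqrt{T-t_i}\}$. Along a subsequence, the dilations by $1/\varrho_i$ about $(x_*,T)$ converge to a tangent flow $\sqrt{-t}\,\Sigma'$. The images of $(x_i,t_i)$ converge to a point $X\ne(0,0)$. Since $r_i/\varrho_i\to0$, the monotonicity formula bounds the entropy of the fine blow-up by the Gaussian density $\Theta$ of this tangent flow at $X$.

If $X$ has negative time, then $\Theta\le1$. Otherwise $X=(\omega,0)$ with $|\omega|=1$, and
\[
\Theta=\lim_{r\to\infty}\cF(\Sigma'-r\omega).
\]
In case (c) this limit is at most $1$, so the fine blow-up is a static plane. In case (b) it is at most $\lambda(S^1\times\R)$, by the structure of the ends. The classification above then applies, and its four nonflat models have the stated properties.
\end{proof}

\begin{Lm}\label{LmBall}
There are $c_0\in(0,\frac1{16}]$ and $j_0$ such that the following holds for $j\ge j_0$. If $X,Y\in\cM^{(j)}$, the time of $X$ lies in $[-2,-\frac18]$, and $\mathbf N$ is the unit spacetime normal at $X$, then
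\[
2c_0\,|\langle Y-X,\mathbf N\rangle|\le|Y-X|^2 .
\]
\end{Lm}

\begin{proof}
Otherwise there are $j_i\to\infty$ and $X_i\neq Y_i$ with $Q_i:=|\langle Y_i-X_i,\mathbf N_i\rangle|/|Y_i-X_i|^2\to\infty$. In particular $Y_i-X_i=(z_i,h_i)\to0$. We drop the index $i$, and we evaluate $\bn$ and $H$ at $X=(x,t)$. Since $\mathbf N=(\bn,H)/\sqrt{1+H^2}$, it is enough for a contradiction to prove
\begin{equation}\label{EqGoal}
|\langle z,\bn\rangle+Hh|\le C|H||z|^2 .
\end{equation}

Let $\rho$ be the regularity scale at $X$. This is the supremum of all $r\le\frac14$ such that, in $B_r(x)\times(t-r^2,t+r^2)$, the track is a single graph over the tangent plane whose parabolic dilation to unit size has spacetime $C^2$ norm at most $1$. If $\rho$ stayed bounded below along a subsequence, Taylor's formula would bound $Q$. So $\rho\to0$.

If the dilations by $1/r$ about $X$ converge to a static plane of multiplicity one, with $r\to0$, then $\rho/r\to\infty$ by \cite{Whi}. Hence the fine blow-up at scale $\rho$ is not a plane. The convergence to it is smooth near the origin, so Lemma \ref{LmFine} gives $|H|\ge c/\rho$. Put $r=\max\{|z|,|h|^{1/2}\}$. Along a subsequence, one of two cases occurs.

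\emph{Case 1: $r/\rho\to0$.} Taylor's formula gives
\[
|\langle z,\bn\rangle+Hh|\le C\big(|z|^2/\rho+h^2/\rho^3\big).
\]
The right side is $o(|z|+|h|/\rho)$, and $|H|\ge c/\rho$. So $|h|\le C\rho|z|$. Substituting this back gives \eqref{EqGoal}.

\emph{Case 2: $\rho\le Cr$.} The fine blow-up at scale $r$ is not a plane, so its time slices are disjoint. Its support contains the origin and the nonzero point $\lim(z/r,h/r^2)$. The spatial part of this point therefore cannot vanish, so $|z|\ge cr$. Then
\[
|\langle z,\bn\rangle+Hh|\le r+|H|r^2\le C|H|(\rho r+r^2)\le C|H||z|^2 . \qedhere
\]
\end{proof}

From now on, $D$ denotes spacetime derivatives and $\nabla$ denotes spatial derivatives in $\R^{n+1}$. For $e\ne0$, $\tr_{e^\perp}$ is the trace over the hyperplane orthogonal to $e$.

\begin{Lm}\label{LmU}
There are $c_1,\Lambda>0$ such that for each $j\ge j_0$ there is a smooth function $U$ near $\R^{n+1}\times[-1,-\frac14]$ with
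\begin{equation}\label{EqU1}
c_1d_j\le|U|\le\min\{d_j,\tfrac1{64}\},\qquad|DU|\le1,\qquad|D^2U|\le\Lambda .
\end{equation}
Moreover, wherever $|U|<c_1$,
\begin{equation}\label{EqU2}
U_t^2+|\nabla U|^2=1,\qquad\nabla U\ne0,\qquad\big|U_t-\tr_{\nabla U^\perp}\nabla^2U\big|\le\Lambda|U| .
\end{equation}
\end{Lm}

\begin{proof}
By Lemma \ref{LmBall}, the two open balls of radius $c_0$ tangent to the track at $X$ do not meet the track. So the signed spacetime distance $\mathsf d$ is smooth where $|\mathsf d|<c_0/2$, with $|D^2\mathsf d|\le C$.

On the track, the MCF equation reads $\mathsf d_t=\tr_{\nabla\mathsf d^\perp}\nabla^2\mathsf d$, and $\nabla\mathsf d\ne0$. Along a normal segment $X+r\mathbf N$ the gradient $D\mathsf d$ is constant. The Hessian is $D^2\mathsf d(X)(\mathrm{Id}+rD^2\mathsf d(X))^{-1}$, which differs from $D^2\mathsf d(X)$ by at most $C|r|$. So $\mathsf d$ satisfies \eqref{EqU2}.

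Take $c_1=c_0/8$ and $U=\zeta(\mathsf d)$. Here $\zeta$ is smooth and odd, $0\le\zeta'\le1$, $\zeta(r)=r$ for $|r|\le c_0/8$, and $\zeta$ is constant on $[c_0/4,\infty)$.
\end{proof}

\section{The stability estimate}\label{SBarrier}

We use White's maximum principle for Brakke flows; see \cite[Theorem A.1]{LS}. Let $f$ be smooth, and suppose that its restriction to $\cN\cap\{t\le\bar t\}$ has a local maximum at a point $(\bar x,\bar t)$ after the initial time. Then at that point
\begin{equation}\label{EqMP}
f_t\ge\tr_n\nabla^2f,
\end{equation}
where $\tr_n$ is the sum of the $n$ smallest eigenvalues.

This has two consequences. Taking $f=-t$ shows that every point of $\cN$ after the initial time is a limit of points of $\cN$ at earlier times. Next, suppose $f(\bar x,\bar t)=0$ and $\nabla f(\bar x,\bar t)\ne0$. Applying \eqref{EqMP} to $f+Kf^2$ and letting $K\to\infty$ gives
\begin{equation}\label{EqMP2}
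f_t\ge\tr_{\nabla f^\perp}\nabla^2f .
\end{equation}

\begin{proof}[Proof of Proposition \ref{PropStab}]
Let $U$ be given by Lemma \ref{LmU}, and let $\mathcal K$ be the compact set $\cN^{(j)}\cap\{-1\le t\le-\frac14\}$, which we may assume is nonempty. The constants $C,\eta,\eps_1$ below depend only on $n,c_1,\Lambda$. After them we choose $\beta\le\frac12$ small, and finally $\kappa$ large. For $\sigma>0$ put
\[
G=\sigma e^{\kappa(t+1)}e^{\beta\sqrt{1+|x|^2}},\qquad g=\frac G{1+G}.
\]
Then
\[
g_t=\kappa g(1-g),\qquad|\nabla g|\le\beta g,\qquad-g\,\mathrm{Id}\le\nabla^2g\le g\,\mathrm{Id}.
\]
In particular $\frac78g(x,t)\le g(y,t)\le\frac87g(x,t)$ when $|x-y|\le\frac14$. We claim that for every $\sigma>4D_j(\cN)$,
\begin{equation}\label{EqClaim}
|U(y,t)|<g(y,t)\qquad\text{whenever }(x,t)\in\mathcal K\text{ and }|y-x|\le\tfrac14g(x,t).
\end{equation}
The proposition follows from this by taking $y=x$, using \eqref{EqU1}, and letting $\sigma\downarrow4D_j(\cN)$.

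{\bf Step 1, a touching point.}
The claim holds at $t=-1$. Indeed, there $|U(x)|\le\frac14\min\{G(x),1\}\le\frac12g(x)$, and so $|U(y)|\le\frac34g(x)<g(y)$. The claim also holds at all times if $\sigma\ge1$. The maximum of $|U|-g$ over the points in \eqref{EqClaim} is continuous in $\sigma$. So if the claim fails, this maximum is zero for some $\sigma>4D_j(\cN)$. It is then attained at some $(\bar x,\bar y,\bar t)$ with $\bar t>-1$.

Replacing $U$ by $-U$ if necessary, we find that $V=U-g$ satisfies $V(\bar y,\bar t)=0$ and
\begin{equation}\label{EqTouch}
V(y,t)\le0\qquad\text{whenever }(x,t)\in\mathcal K\text{ and }|y-x|\le\tfrac14g(x,t).
\end{equation}
Put
\[
s=g(\bar y,\bar t)\le\tfrac1{64},\qquad r=\tfrac14g(\bar x,\bar t)\in[\tfrac7{32}s,\tfrac27s],\qquad q=|\nabla V(\bar y,\bar t)|\le\tfrac98 .
\]
Unless stated otherwise, derivatives of $U$ and $V$ are evaluated at $(\bar y,\bar t)$.

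Let $e(x)$ be a smooth vector field near $\bar x$ with $|e|\le1$ and $\bar x+re(\bar x)=\bar y$. By \eqref{EqTouch}, the function
\begin{equation}\label{EqTest}
f(x,t)=V\big(x+\tfrac14g(x,t)e(x),\,t\big)
\end{equation}
has a local maximum on $\mathcal K$ at $(\bar x,\bar t)$, with value zero. At this point
\begin{equation}\label{EqFt}
f_t\le U_t-\kappa s(1-s)+\kappa rq\le U_t-\tfrac12\kappa s .
\end{equation}
If $e$ is constant, then $|\nabla^2f|\le C$, and \eqref{EqMP} gives
\begin{equation}\label{EqSmall}
\kappa s\le C .
\end{equation}
So $s$ is as small as we like when $\kappa$ is large. In particular \eqref{EqU2} holds at time $\bar t$ on the ball $B=\overline{B_r(\bar x)}$, where $|U|\le2s$.

{\bf Step 2, we have $q\ge\eta s$ for a small constant $\eta\in(0,1)$.}
Suppose $q<\eta s$. Then $|\nabla U|\le Cs$ on $B$. By \eqref{EqU2}, either $U_t\ge\frac12$ on all of $B$, or $U_t\le-\frac12$ on all of $B$.

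In the first case, \eqref{EqU2} gives $\tr_{\nabla U^\perp}\nabla^2V\ge\frac14$ on $B$. Let $h(y)=\frac1{10n}(|y-\bar x|^2-r^2)$. Then $V-h$ has no interior maximum in $B$, because at such a point the trace would be at most $\frac15$. Since $V\le0=h$ on $\partial B$, we get $V\le h$ on $B$. As $V(\bar y,\bar t)=0$, the point $\bar y$ lies on $\partial B$, and
\[
q\ge\frac r{5n}\ge\frac s{25n}.
\]
This is impossible if $\eta<1/(25n)$.

In the second case, put $a=1/(4\eta s)$. We have $V_t\le-\frac12$ and $qa\le\frac14$. By Taylor's formula, $V(y,t)>0$ whenever $t<\bar t$ is close to $\bar t$ and $|y-\bar y|\le a(\bar t-t)$. Therefore, by \eqref{EqTouch}, the function
\[
\tilde f(x,t)=\tfrac14g(x,t)+a(\bar t-t)-|x-\bar y|
\]
is negative on $\mathcal K$ at times slightly before $\bar t$. It is nonpositive on $\mathcal K$ at time $\bar t$, since every point there is a limit of earlier points. But $\tilde f(\bar x,\bar t)\ge0$. So $|\bar x-\bar y|=r$, and $(\bar x,\bar t)$ is a local maximum of $\tilde f$ on $\mathcal K\cap\{t\le\bar t\}$. Now \eqref{EqMP} and \eqref{EqSmall} give
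\[
a\le\kappa r+\frac nr+n\le\frac Cs .
\]
This is impossible if $\eta$ is small.

{\bf Step 3, the gain from the displacement.}
Now $q>0$. Put $\nu=\nabla V/q$. Since $\bar y$ maximizes $V$ on $B$, we have $\bar y=\bar x+r\nu$. Let $\pi$ be the orthogonal projection onto $\nu^\perp$, and let $S=\pi\circ\nabla^2V\circ\pi$. Put $\eps=\eps_1s/q\le\eps_1/\eta$. We fix $\eps_1\le\frac15$ so small that $\eps\le1$ and $\eps|S|\le\frac12$. Note that $\eps\le r/q$.

In \eqref{EqTest} we now take
\[
e(x)=\frac{\nu+\frac\eps rS(x-\bar x)}{\big|\nu+\frac\eps rS(x-\bar x)\big|}.
\]
At $(\bar x,\bar t)$, the map $x\mapsto x+\frac14ge$ has differential $\mathsf Tz=z+\eps Sz+\frac14\langle\nabla g,z\rangle\nu$. Direct differentiation gives $\nabla f=q(\nu+\frac14\nabla g)\neq0$ and
\[
\nabla^2f(z,z)=\nabla^2V(\mathsf Tz,\mathsf Tz)+\frac q4\nabla^2g(z,z)-\frac{q\eps^2}r|Sz|^2 .
\]
Since $q\eps^2/r\le\eps$, we have $|\nabla^2f|\le C$. The angle between $\nabla f$ and $\nu$ is at most $Cs$. Therefore
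\[
\tr_{\nabla f^\perp}\nabla^2f\ge\tr\big(S(\mathrm{Id}+\eps S)^2\big)-\eps|S|^2-Cs\ge\tr S+\frac\eps2|S|^2-Cs .
\]

On the other hand, $\nabla U=q\nu+\nabla g(\bar y,\bar t)$ and $|\nabla g(\bar y,\bar t)|\le\beta s$. If $\beta\le\eta/2$, the angle between $\nabla U$ and $\nu$ is at most $C\beta s/q$. So \eqref{EqU2} gives
\begin{equation}\label{EqAngle}
|U_t-\tr S|\le Cs+C\beta s/q .
\end{equation}
Combining the last two estimates with \eqref{EqMP2} and \eqref{EqFt}, and dividing by $s$, we obtain
\begin{equation}\label{EqFinal}
\frac\kappa2\le C+\frac1q\Big(C\beta-\frac{\eps_1}2|S|^2\Big).
\end{equation}

If $q\ge\frac12$, the right side of \eqref{EqFinal} is at most $C$. If $q<\frac12$, then $|\nabla U|\le\frac35$, so $|U_t|\ge\frac45$. By \eqref{EqAngle} and Step 2,
\[
|\tr S|\ge\tfrac45-Cs-C\beta/\eta\ge\tfrac12
\]
once $\beta$ is small and $\kappa$ is large. Then $|S|^2\ge1/(4n)$, and the bracket in \eqref{EqFinal} is negative for small $\beta$. In both cases $\kappa\le C$, which is false for large $\kappa$. This proves \eqref{EqClaim}.
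\end{proof}

\end{document}
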